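\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\rm HH}}
\newcommand{\THH}{{\rm THH}}
\newcommand{\TC}{{\rm TC}}
\newcommand{\TP}{{\rm TP}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\can}{{\rm can}}
\newcommand{\crys}{{\rm crys}}
\newcommand{\Spec}{{\rm Spec}}

\begin{document}

\title{Syzygies and Rational Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

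\begin{abstract}
The theorem of Ax and Katz involves the sum of the degrees of all the equations of a variety over $\F_q$, and is empty for most varieties which are not complete intersections. We prove a version of it which depends only on syzygies. If $X\subset \P^N$ is any $m$-regular closed subscheme of dimension $n$, with $m\ge 2$, then the slopes of Frobenius on its rigid cohomology in degrees $\ge n$ are at least $\lfloor (n+1)/m\rfloor$, whatever the singularities and the number of equations. A sharper form of this bound gives Katz's exponent for complete intersections (Theorem \ref{thm1.1}). As an application, an arithmetically Cohen--Macaulay smooth Fano variety of dimension $n$ with $\omega_X\cong\sO_X(-r)$, $r\le n$, satisfies $|X(\F_q)|\equiv|\P^n(\F_q)|$ modulo $q^{\lceil (3r-2n)/(n+2-r)\rceil}$ (Theorem \ref{thm1.2}).
\end{abstract}
\maketitle

\section{Introduction}

The theorem of Chevalley and Warning has been extended in two directions. The first one forgets the equations and keeps the modulus $q$. By Esnault \cite{EFano}, a smooth Fano variety $X$ over $\F_q$ has $1$ modulo $q$ rational points. Blickle and Esnault \cite{BE} obtain the same congruence for varieties with Witt-rational singularities and trivial Chow group of $0$-cycles. They rely on the theorem of Berthelot, Bloch and Esnault \cite{BBE}, which describes the part of slope $<1$ of the rigid cohomology of a singular variety by Witt vectors.

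The second direction keeps the equations and improves the modulus. By Ax \cite{Ax} and Katz \cite{Ka}, if $X\subset\P^N$ is defined by forms of degrees $d_1,\dots,d_s$, then
\begin{equation}\label{1.1}
|X(\F_q)|\equiv|\P^N(\F_q)| \ \text{ modulo } q^\mu,\qquad \mu=\Big\lceil\frac{N+1-\sum d_j}{\max d_j}\Big\rceil .
\end{equation}
Here and below, a congruence with exponent $\le 0$ is an empty statement. The corresponding divisibility of the eigenvalues of Frobenius, with improvements beyond the middle degree, is studied by Esnault and Katz \cite{EK} and by Wan and Zhang \cite{WZ}. In the middle degree these bounds deteriorate with each additional equation. Already for a quadric section of the Grassmannian $G(2,5)\subset\P^9$, the exponent $\mu$ is negative.

The aim of this note is to obtain higher powers of $q$ without counting equations, and without any assumption on the singularities. Let $k$ be a perfect field of characteristic $p>0$. We write $H^i(X)$ for the rigid cohomology of a $k$-scheme $X$, with coefficients in $K={\rm Frac}(W)$, $W=W(k)$. For a closed subscheme $X\subset \P^N$ with homogeneous coordinate ring $R$, we use two invariants. The first one is Castelnuovo--Mumford regularity: $X$ is {\it $m$-regular} if its ideal sheaf is. For the second one, let $t_j(R)$ be the largest degree occurring in $\Tor_j^R(k,k)$. Given an integer $d\ge 2$, we say that $R$ has {\it growth $d$} if
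\begin{equation}\label{1.2}
t_j(R)\le j+(d-2)\lfloor j/2\rfloor \quad\text{for all } j\ge 0 .
\end{equation}
Thus growth $2$ means that $R$ is a Koszul algebra. A complete intersection of forms of degrees $\le d$ has growth $d$. If $X$ is $m$-regular with $m\ge 2$, one can always take $d=m$ (Lemma \ref{lem3.1}). Our main theorem, proven in section \ref{sec3}, reads as follows.

\begin{thm}\label{thm1.1}
Let $X\subset\P^N$ be a closed subscheme of dimension $n$ over a perfect field of characteristic $p>0$. Assume that $X$ is $m$-regular, $m\ge 2$, and that its homogeneous coordinate ring has growth $d$. Then for every $i$, the slopes of Frobenius on $H^i(X)$ are at least
\[
\Big\lceil\frac{n+2-m}{d}\Big\rceil+\Big\lfloor\frac{i-n}{2}\Big\rfloor .
\]
In particular, they are at least $\lfloor (n+1)/m\rfloor$ for $i\ge n$.
\end{thm}

For a nonlinear complete intersection, one has $m=1+\sum(d_j-1)$ and $d=\max d_j$, and the first term is exactly the exponent $\mu$ of \eqref{1.1}. If $X$ is smooth, Theorem \ref{thm1.1} implies that the slopes on $H^i(X)$ are at least $\lfloor(i+1)/m\rfloor$ for all $i\le n$ (Corollary \ref{cor3.3}).

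For Fano varieties we deduce congruences which join the two directions above.

\begin{thm}\label{thm1.2}
Let $X\subset\P^N$ be a smooth variety of dimension $n\ge 1$ over $\F_q$ with $\omega_X\cong\sO_X(-r)$. Assume that its homogeneous coordinate ring is Cohen--Macaulay of growth $d$. One can always take $d=\max(2,n+2-r)$.
\begin{itemize}
\item[(i)] If $Y\subset X$ is cut out by $s\ge 1$ forms of degrees $d_1,\dots,d_s$ and has dimension $n-s$, then, whatever its singularities,
\[
|Y(\F_q)|\equiv|X(\F_q)| \ \text{ modulo } q^\mu,\qquad \mu=\Big\lceil\frac{r-\sum d_j}{\max(d,d_1,\dots,d_s)}\Big\rceil .
\]
\item[(ii)] One has
\[
|X(\F_q)|\equiv|\P^n(\F_q)| \ \text{ modulo } q^{\lambda},\qquad \lambda=\Big\lceil\frac{3r-2n}{d}\Big\rceil .
\]
\end{itemize}
\end{thm}

For $r\le n$, a hypersurface with the same $n$ and $r$ has degree $n+2-r$, and Ax's exponent for it is $\lceil r/(n+2-r)\rceil$. Part (ii) shows that all the varieties of Theorem \ref{thm1.2} reach this exponent up to a loss of at most $2$. We do not know whether the loss can be avoided. Nor do we prove the statement on higher dimensional cycles which should underlie these congruences. It is open even for hypersurfaces.

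The method replaces the Witt vector cohomology of \cite{BBE} and \cite{BE}, which sees only the slopes $<1$, by Hochschild homology $\HH_j(X)=\HH_j(X/k)$. On the one hand, Hochschild homology can be estimated from the syzygies of $R$. On the other hand, it bounds all the slopes, even on a singular scheme:

\begin{prop}\label{prop1.3}
Let $X$ be a projective scheme over a perfect field of characteristic $p>0$, and let $\nu\ge 0$ be an integer such that $\HH_j(X)=0$ for all $j<-\nu$. Then the slopes of Frobenius on $H^i(X)$ are at least $\lceil (i-\nu)/2\rceil$.
\end{prop}

For smooth $X$, this is a variant of Mazur's theorem \cite{Ma}, and it can be read off from the work of Hesselholt \cite{He} and of Antieau and Bragg \cite{AB} on topological Hochschild homology. The point here is that $X$ is arbitrary. Part (ii) of Theorem \ref{thm1.2} requires in addition some control of the cohomology of $X$ in low degrees. We get it in section \ref{sec4} by applying Barth's theorem to the lines through a point. The use of Barth's theorem on these varieties of lines goes back at least to Ionescu and Russo \cite{IR}.

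\section{Hochschild homology and slopes}\label{sec2}

\subsection{Characteristic 0}
If $X$ is smooth and projective over a field of characteristic $0$, the theorem of Hochschild, Kostant and Rosenberg gives
\begin{equation}\label{2.1}
\HH_j(X)=\bigoplus_{a-b=j}H^b(X,\Omega^a_X).
\end{equation}
So $\HH_j(X)$ vanishes for all $j<-\nu$ precisely when, for every $i$, de Rham cohomology in degree $i$ lies in the step $\lceil(i-\nu)/2\rceil$ of the Hodge filtration. Proposition \ref{prop1.3} is the $p$-adic counterpart of one half of this equivalence. The decomposition \eqref{2.1} is not available in small characteristic, and we use topological Hochschild homology instead.

\subsection{Characteristic $p>0$}\label{sec2.2}
We list the facts which we need. All schemes are separated and of finite type over the perfect field $k$.

\smallskip
(a) The spectrum $\THH(Y)$ is bounded below and carries an action of the circle $S^1$. Its homotopy fixed points are denoted by $\TC^-(Y)$, and its Tate construction by $\TP(Y)$. There are functorial cofibre sequences
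\begin{gather}
\THH(Y)[2]\to\THH(Y)\to\HH(Y),\label{2.2}\\
\THH(Y)_{hS^1}[1]\to\TC^-(Y)\xrightarrow{\can}\TP(Y),\label{2.3}
\end{gather}
and a functorial map $\varphi:\TC^-(Y)\to\TP(Y)$. On homotopy groups, $\can$ is $W$-linear and $\varphi$ is Frobenius linear. See \cite{NS} and \cite{BMS}, section 6.

\smallskip
(b) If $Y$ is a local complete intersection, then $\TC^-(Y)$ and $\TP(Y)$ carry functorial, complete and exhaustive decreasing filtrations $\Fil^w$, $w\in\Z$, which are respected by $\can$ and $\varphi$. One has
\[
\gr^w\TP(Y)=C(Y)[2w],\qquad \gr^w\TC^-(Y)=N^{\ge w}C(Y)[2w].
\]
Here $C(Y)$ is crystalline cohomology completed for the Nygaard filtration $N^{\ge\bullet}$. The graded pieces of the latter are finite extensions of complexes $R\Gamma(Y,\bigwedge^aL_{Y/k})[-a]$. If $Y$ is smooth, the natural map $R\Gamma_{\crys}(Y/W)\to C(Y)$ is an isomorphism. On $\gr^w$, the map $\can$ then becomes an isomorphism after inverting $p$, and $\varphi\circ\can^{-1}$ is $p^{-w}$ times the crystalline Frobenius. See \cite{BMS}, Theorems 1.10 and 1.12 and section 8.

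\smallskip
(c) In the situation of (b), the group $\Z_p^\times$ acts functorially on the filtered spectrum $\TP(Y)$ by Adams operations, and $\gamma\in\Z_p^\times$ acts on $\gr^w$ by $\gamma^w$. See \cite{BMS}, section 9.4.

\smallskip
(d) For proper $Y$ there is a functorial map from rigid cohomology to $R\Gamma_{\crys}(Y/W)\otimes K$, which is compatible with Frobenius and is an isomorphism if $Y$ is smooth \cite{Be1}. Every projective scheme has a proper hypercovering by smooth projective schemes \cite{deJ}, and rigid cohomology satisfies descent for it \cite{Ts}.

\smallskip
The filtration in (b) is used below only on smooth schemes and on one hypersurface. The scheme which we want to understand sits in between.

\begin{lem}\label{lem2.1}
Let $X'\to Z$ be a morphism of projective $k$-schemes, where $Z$ is a local complete intersection. Assume that $\HH_j(X')=0$ for $j<-\nu$. Then the slopes on the image $M$ of $H^i(Z)\to H^i(X')$ are at least $w=\lceil(i-\nu)/2\rceil$.
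\end{lem}

\begin{proof}
Put $b=2w-i$, so that $b\le 1-\nu$. By \eqref{2.2}, the lowest nonzero homotopy groups of $\THH(X')$ and of $\HH(X')$ agree. Hence $\THH(X')$, and with it $\THH(X')_{hS^1}$, has no homotopy in degrees $\le b-2$. By \eqref{2.3},
\begin{equation}\label{2.4}
\can:\pi_b\TC^-(X')\to\pi_b\TP(X') \ \text{ is surjective.}
\end{equation}

Let $X'_\bullet\to X'$ be a hypercovering as in (d). We evaluate functors on $X'_\bullet$ by totalization, and set
\[
E=\pi_b\big((\TP/\Fil^{w+1})(X'_\bullet)\big),\qquad
E^-=\pi_b\big((\TC^-/\Fil^{w+1})(X'_\bullet)\big).
\]
The piece $\gr^v$ has no homotopy above degree $2v$, so only finitely many $v$ contribute. Thus $E$ is a finitely generated $W$-module, and $\can:E^-\otimes K\to E\otimes K$ is bijective. Put $\Phi=\varphi\circ\can^{-1}$, acting on $E\otimes K$. The image $\Lambda$ of $\pi_b\TP(X')$ in $E\otimes K$ is a finitely generated $W$-module, and \eqref{2.4} shows that
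\begin{equation}\label{2.5}
\Phi(\Lambda)\subset\Lambda .
\end{equation}

By (b) and (d), one has $H^i(X')=\pi_b\gr^w\TP(X'_\bullet)\otimes K$. This space maps to $E\otimes K$. The kernel comes from $\pi_{b+1}$ of $(\TP/\Fil^{w})(X'_\bullet)$, where only Adams weights $<w$ occur, so it is zero by (c). We regard $H^i(X')$ as a subspace of $E\otimes K$. On it, $\Phi$ is $p^{-w}$ times Frobenius.

We claim that $M\subset\Lambda\otimes K$. If $Z$ is embedded in $\P^N$, the complexes $\bigwedge^aL_{Z/k}[-a]$ lie in cohomological degrees $[0,N]$. Hence $C(Z)$ has no cohomology in large degrees. Therefore $\pi_{b-1}\Fil^{w+1}\TP(Z)$ has a finite filtration, on whose graded pieces only Adams weights $>w$ occur. By (c), the map
\[
\pi_b\Fil^w\TP(Z)\otimes K\to\pi_b\gr^w\TP(Z)\otimes K=H^i(C(Z))\otimes K
\]
is then surjective. By (d), the map $H^i(Z)\to H^i(X')$ factors through $H^i(C(Z))\otimes K$. So $M$ lies in the image of $\pi_b\TP(Z)\otimes K$ in $E\otimes K$. As $\TP(Z)\to\TP(X'_\bullet)$ factors through $\TP(X')$, the claim follows.

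By the claim and \eqref{2.5}, $M\cap\Lambda$ is a lattice in $M$ which is stable under $p^{-w}$ times Frobenius. This proves the lemma.
\end{proof}

To reach all of $H^i(X)$, we use the Cayley trick.

\begin{proof}[Proof of Proposition \ref{prop1.3}]
Embed $X$ as a proper closed subscheme of a projective space $P$. Choose nonzero forms $f_0,\dots,f_v$ of the same degree, with $v\ge 1$, which generate its ideal sheaf. Set
\[
X'=X\times\P^v\ \subset\ Z=\Big\{\sum_j y_jf_j=0\Big\}\ \subset\ P\times\P^v .
\]
Then $Z$ is a hypersurface, and $\HH(X')=\HH(X)^{\oplus(v+1)}$. By Lemma \ref{lem2.1}, the image $M$ of $H^{i+2v}(Z)$ in $H^{i+2v}(X')$ has slopes at least $\lceil(i-\nu)/2\rceil+v$.

Let $\xi$ be the hyperplane class of $\P^v$, so that $H^*(X')=\bigoplus_{j\le v}H^*(X)\xi^j$. Let $M_0\subset H^i(X)$ be the space of coefficients of $\xi^v$ of the elements of $M$. Its slopes are at least $\lceil(i-\nu)/2\rceil$. It remains to treat $H^i(X)/M_0$.

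The open set $Z\setminus X'$ is a $\P^{v-1}$-bundle over $P\setminus X$. So for $x\in H^i(X)$, the boundary of $x\xi^v$ in $H_c^{i+2v+1}(Z\setminus X')$ can be written uniquely as
\[
\partial(x\xi^v)=\sum_{j<v}u_j\xi^j,\qquad u_j\in H_c^{i+2v+1-2j}(P\setminus X).
\]
Sending $x$ to the images of the $u_j$ in $H^*(P)$ defines a map
\begin{equation}\label{2.6}
H^i(X)\to\bigoplus_{j<v}H^{i+2v+1-2j}(P)(v-j),
\end{equation}
which is compatible with Frobenius. If $x$ is in its kernel, then $u_j=\partial x_j$ for some $x_j\in H^*(X)$. Then $x\xi^v-\sum x_j\xi^j$ has boundary zero, so it lies in $M$, and $x\in M_0$. Thus $H^i(X)/M_0$ is a subquotient of the target of \eqref{2.6}. This target is zero if $i$ is even. If $i$ is odd, its only slope is $(i+1)/2$, which is at least $\lceil(i-\nu)/2\rceil$. This finishes the proof.
\end{proof}

\section{Syzygies and Hochschild homology}\label{sec3}

\subsection{Growth}
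Let $k$ be any field, and let $R$ be a graded quotient of $S=k[x_0,\dots,x_N]$. The regularity of a graded $R$-module always means its regularity over $S$. If $R$ is the homogeneous coordinate ring of an $m$-regular scheme, it has regularity $\le m-1$. The following estimates are classical. The first one is a form of Serre's bound on Poincar\'e series, and the second one is due to Shamash (see \cite{Av}, chapter 3).

\begin{lem}\label{lem3.1}
\begin{itemize}
\item[(i)] If $R$ has regularity $\le m-1$ and $m\ge 2$, then $R$ has growth $m$.
\item[(ii)] If $R$ has growth $d$ and $f\in R$ is a nonzerodivisor of degree $e\ge 1$, then $R/f$ has growth $\max(d,e)$.
\end{itemize}
\end{lem}

\begin{proof}
Condition \eqref{1.2} says that $t_{2a}\le ad$ and $t_{2a+1}\le ad+1$ for all $a\ge 0$. Let $F_\bullet$ be the minimal free resolution of $k$ over $R$.

(i) Write $0\to M_{j+1}\to F_j\to M_j\to 0$ with $M_0=k$, and let $\rho_j$ be the regularity of $M_j$. As $\Tor_1^R(M_j,k)$ is a quotient of $\Tor_1^S(M_j,k)$, one has $t_{j+1}\le\rho_j+1$. The exact sequence gives $\rho_{j+1}\le\max(t_j+m-1,\rho_j+1)$. Assume that $t_{2a}$ and $\rho_{2a}$ are at most $am$, which is true for $a=0$. Then $t_{2a+1}\le am+1$ and $\rho_{2a+1}\le am+m-1$. Hence $t_{2a+2}$ and $\rho_{2a+2}$ are at most $(a+1)m$.

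(ii) Shamash's construction gives a free resolution of $k$ over $R/f$ whose $j$-th term is $\bigoplus_{a\ge 0}(F_{j-2a}/f)(-ae)$. Therefore $t_j(R/f)\le\max_a\,(t_{j-2a}(R)+ae)$.
\end{proof}

\subsection{Hochschild homology of the cone}

\begin{prop}\label{prop3.2}
Let $X\subset\P^N$ be an $m$-regular closed subscheme of dimension $n$ over a field $k$, with $m\ge 2$. Assume that its homogeneous coordinate ring $R$ has growth $d$, and put $\kappa=\lceil(n+2-m)/d\rceil$. Then $2\kappa-2-n<0$, and
\[
\HH_j(X)=0\quad\text{for } j\le 2\kappa-2-n .
\]
\end{prop}

\begin{proof}
One always has $\HH_j(X)=0$ for $j<-n$, so we may assume $\kappa\ge 1$. Then
\begin{equation}\label{3.1}
2(\kappa-1)\le d(\kappa-1)<n+2-m\le n,
\end{equation}
which gives the first assertion. Let $V=\Spec_X\bigoplus_{a\ge 0}\sO_X(a)$, with zero section $\iota:X\to V$. The complement $U=V\setminus X$ is $\Spec(R)$ minus the vertex. The action of $\G_m$ grades the Hochschild homology of $V$ and of $U$, and we denote the part of weight $0$ by a superscript $0$.

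We first compute on $U$. One has $\Tor_j^{R\otimes_kR}(R,k)=\Tor_j^R(k,k)$. So the minimal free resolution of $R$ over $R\otimes_kR$ shows that $\HH(R)=R\otimes^L_{R\otimes_kR}R$ is represented by a complex of graded $R$-modules with $j$-th term $R\otimes_k\Tor_j^R(k,k)$. Hochschild homology commutes with localization. Hence $\HH(U)^0$ is the hypercohomology of a complex on $X$ whose term in homological degree $j$ is a sum of sheaves $\sO_X(-a)$ with $a\le t_j(R)$.

The group $H^e(X,\sO_X(-a))$, $e\le n$, of such a sheaf contributes in homological degree $j-e$. Suppose that $j-e\le 2\kappa-2-n$. Then $e\ge 1$ and $j\le 2\kappa-2$. By \eqref{1.2} and \eqref{3.1},
\[
a\le j+(d-2)(\kappa-1)\le e-n+d(\kappa-1)<e+2-m .
\]
Thus $-a\ge m-1-e$, and $H^e(X,\sO_X(-a))=0$ because $\sO_X$ is $(m-1)$-regular. We conclude that
\begin{equation}\label{3.2}
\HH_j(U)^0=0\quad\text{for } j\le 2\kappa-2-n .
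\end{equation}

To descend to $X$, we use the localization sequence \cite{Ke}
\[
\HH(V\text{ on }X)\to\HH(V)\to\HH(U).
\]
Restriction $\iota^*$ identifies $\HH(V)^0$ with $\HH(X)$, and kills the other weights. Push-forward $\iota_*$ of perfect complexes induces a map $\HH(X)\to\HH(V\text{ on }X)^0$, which is an isomorphism. Indeed, this is local on $X$, so by the K\"unneth formula we may take $X=\Spec(k)$ and $V=\A^1$ with coordinate $t$. Then the part of weight $0$ is the line spanned by $dt/t\in H^1_{\{0\}}(\Omega^1_{\A^1})$, which is the class of the origin. Finally, $\iota^*\iota_*$ is multiplication by $\eta=1-[\sO_X(1)]\in K_0(X)$. We obtain exact sequences
\[
\HH_j(X)\xrightarrow{\ \eta\ }\HH_j(X)\to\HH_j(U)^0 .
\]
In the range of \eqref{3.2}, the map $\eta$ is surjective. Since $\eta^{N+1}=0$, the group $\HH_j(X)$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
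By Proposition \ref{prop3.2}, we can apply Proposition \ref{prop1.3} with $\nu=n+1-2\kappa\ge 0$. So the slopes on $H^i(X)$ are at least
\[
\Big\lceil\frac{i-n-1+2\kappa}{2}\Big\rceil=\kappa+\Big\lfloor\frac{i-n}{2}\Big\rfloor .
\]
By Lemma \ref{lem3.1}(i) we may take $d=m$, and then $\kappa=\lfloor(n+1)/m\rfloor$.
\end{proof}

Now let $X$ be smooth of pure dimension $n$, and let $Y\subset X$ be cut out by $s$ forms. Then $X\setminus Y$ is smooth and is a union of $s$ affine open sets, so it has no cohomology in degrees $\ge n+s$. By Poincar\'e duality \cite{Be2}, $H^i_c(X\setminus Y)=0$ for $i\le n-s$. Thus
\begin{equation}\label{3.3}
H^i(X)\to H^i(Y) \ \text{ is bijective for } i<n-s, \text{ injective for } i=n-s .
\end{equation}

\begin{cor}\label{cor3.3}
In Theorem \ref{thm1.1}, assume that $X$ is smooth of pure dimension $n$, and let $1\le i\le n$. Then the slopes on $H^i(X)$ are at least $\lfloor(i+1)/m\rfloor$. If the homogeneous coordinate ring is Cohen--Macaulay, they are at least $\lceil(i+2-m)/d\rceil$.
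\end{cor}

\begin{proof}
We may extend $k$. A general linear section $Y$ of dimension $i$ is again $m$-regular. In the Cohen--Macaulay case, its homogeneous coordinate ring is the quotient of that of $X$ by a regular sequence of linear forms, so it has growth $d$ by Lemma \ref{lem3.1}(ii). We apply Theorem \ref{thm1.1} to $Y$ and use \eqref{3.3}.
\end{proof}

\begin{rmk}
Proposition \ref{prop3.2} holds in any characteristic. So by \eqref{2.1} and the weak Lefschetz theorem, Corollary \ref{cor3.3} is also true in characteristic $0$, with Hodge type in place of slopes.
\end{rmk}

\section{Fano varieties and lines}\label{sec4}

\subsection{Cohomology in low degrees}
In this subsection, $k$ is algebraically closed and $H^i$ denotes cohomology with coefficients in $\Q_\ell$, where $\ell$ is invertible in $k$. We ignore Tate twists and write $h$ for the hyperplane class.

We need Barth's theorem for singular subschemes. We recall its proof, which uses Deligne's join construction as in \cite{FL}.

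\begin{lem}\label{lem4.1}
Let $L\subset\P^M$ be a nonempty closed subscheme which is locally defined by $c$ equations. Then $H^j(\P^M)\to H^j(L)$ is bijective for $j\le M-2c$, and injective for $j=M-2c+1$.
\end{lem}

\begin{proof}
Injectivity holds because $\dim L\ge M-c$. Let $\hat L\subset\A^{M+1}\setminus\{0\}$ be the cone over $L$, and let $g:J=(\hat L\times\hat L)/\G_m\to\P^{2M+1}$ be the natural locally closed embedding. As $J$ is locally defined by $2c$ equations, the complex $Rg_*\Q_\ell[2M+1-2c]$ lies in perverse degrees $\ge 0$. By Artin vanishing (\cite{BBD}, section 4.1), one has $H^j_c(A,Rg_*\Q_\ell)=0$ for $j\le 2M-2c$ and for every affine open set $A\subset\P^{2M+1}$.

The diagonal linear space $\P^M\subset\P^{2M+1}$ meets the closure of $J$ only inside $J$, and it meets $J$ in a copy of $L$. Its complement is a union of $M+1$ affine open sets. By Mayer--Vietoris, $Rg_*\Q_\ell$ has no compactly supported cohomology on this complement in degrees $\le M-2c$. Hence $H^j(J)\to H^j(L)$ is injective for $j\le M-2c$.

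For $\alpha\in H^j(L)$ in this range, the two pull-backs of $\alpha$ to $J$ therefore agree. If $j=0$, this says that $L$ is connected. If $j>0$, we restrict to a fibre of the second projection, and find that $\alpha$ vanishes on $\hat L$. By the Gysin sequence, $\alpha\in h\cdot H^{j-2}(L)$. We conclude by induction on $j$.
\end{proof}

In characteristic $0$, the case $i=2$ of the next proposition is contained in a theorem of Wi\'sniewski \cite{Wi}.

\begin{prop}\label{prop4.2}
Let $X\subset\P^N$ be smooth and connected of dimension $n\ge 1$, with $\omega_X\cong\sO_X(-r)$. Then $H^i(\P^N)\to H^i(X)$ is bijective for $i<2r-n$.
\end{prop}

\begin{proof}
Injectivity is clear, as $r\le n+1$. We may assume that $2r\ge n+2$ and that $k$ is uncountable. Any two points of $X$ are joined by a chain of rational curves (\cite{Ko}, V.2.13). By bend and break with two fixed points (\cite{Ko}, II.5), the curves can be taken to have anticanonical degree $\le n+1<2r$. They are then lines. Thus
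\begin{equation}\label{4.1}
\text{any two points of $X$ are joined by a chain of lines in $X$.}
\end{equation}

Let $F$ be the scheme of lines in $X$, let $U\to F$ be the universal line, and let $u:U\to X$ be the evaluation map. The tangent direction embeds $U$ over $X$ in the bundle $\P(T_X)$ of tangent lines. The fibre $L_x=u^{-1}(x)\subset\P^{n-1}$ is not empty by \eqref{4.1}. At a line with normal bundle $\mathcal N$, its tangent space is $H^0(\mathcal N(-1))$, and the obstructions lie in $H^1(\mathcal N(-1))$. Since $\chi(\mathcal N(-1))=r-2$, the subscheme $L_x\subset\P^{n-1}$ is locally defined by $n+1-r$ equations. By Lemma \ref{lem4.1}, the relative groups $H^j(\P^{n-1},L_x)$ vanish for $j\le 2r-n-2$ and for all $x$. By proper base change and the Leray spectral sequence,
\begin{equation}\label{4.2}
H^j(\P(T_X))\to H^j(U) \ \text{ is surjective for } j\le 2r-n-3 .
\end{equation}

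Let $\alpha\in H^i(X)$ with $0<i<2r-n$. By induction, we may assume that the cohomology of $X$ in degrees $<i$ is spanned by powers of $h$. Let $\sigma_1,\sigma_2$ be the Chern classes of the dual of the tautological rank $2$ bundle on $F$. On $U$ one has $h^2-\sigma_1h+\sigma_2=0$, and the tautological class of $\P(T_X)$ restricts to $\sigma_1-2h$. Write $u^*\alpha=\alpha_1+h\alpha_2$ with $\alpha_1\in H^i(F)$ and $\alpha_2\in H^{i-2}(F)$. By \eqref{4.2} and the induction hypothesis, the pull-back of $\alpha_2$ to $U$ is a polynomial in $h$ and $\sigma_1$. It is zero if $i$ is odd.

Consider $U\times_FU$, with its two maps $x,z$ to $X$. We write $\alpha_x$, $h_x$, and so on, for the pull-backs. Then $\alpha_x-\alpha_z=(h_x-h_z)\alpha_2$, and the quadratic relation gives $(h_x-h_z)(\sigma_1-h_x-h_z)=0$. So we can eliminate $\sigma_1$, and obtain
\begin{equation}\label{4.3}
\alpha_x-\alpha_z=Q(h_x,h_z)\quad\text{on } U\times_FU .
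\end{equation}
Here $Q=0$ if $i$ is odd, and $Q$ is a homogeneous polynomial of degree $a$ if $i=2a$. Exchanging $x$ and $z$ and averaging, we may take $Q$ antisymmetric. After subtracting a multiple of $h^a$ from $\alpha$, we may then assume that
\[
Q(h_x,h_z)=\sum_{j=1}^{a-1}\gamma_j\,h_x^{a-j}h_z^{j}.
\]

We claim that all $\gamma_j$ vanish. Fix a point $y\in X$. Consider the projective scheme of chains consisting of a line through $y$, a point $z$ on it, a line through $z$, and a point $x$ on this second line. The lines through any point sweep out a set of dimension $\ge r-1$. So the scheme of chains contains an integral closed subscheme $B$ of dimension $2r-2$ on which the map $(x,z)$ to $X\times X$ is generically finite. Put $e=\dim x(B)$ and $\delta=2r-2-e$. Both numbers are at most $n$, hence both are at least $2r-2-n\ge a-1$. Moreover $h_x^eh_z^\delta\ne 0$ on $B$, because $z$ is generically finite on a general fibre of $x$. Applying \eqref{4.3} to the two lines, and using that $y$ is constant, we get
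\[
\alpha_x=\sum_{j=1}^{a-1}\gamma_j\,h_x^{a-j}h_z^{j}\quad\text{on } B .
\]
Suppose that some $\gamma_j\ne 0$, and take the largest such $j$. Multiply the equation by $h_x^{e-a+j}h_z^{\delta-j}$. Classes of degree $>2e$ which are pulled back by $x$ vanish on $B$. What remains is $0=\gamma_jh_x^eh_z^\delta$, which is a contradiction. This proves the claim.

Thus $\alpha_x=\alpha_z$ on $U\times_FU$. By \eqref{4.1}, and since $k$ is uncountable, there is an integer $b$ such that the projective scheme of chains of $b$ lines starting at $y$ maps onto $X$ by the end point. The pull-back of $\alpha$ by this map is zero. As $X$ is smooth, pull-back by a surjective projective morphism is injective. So $\alpha=0$, which finishes the proof.
\end{proof}

\subsection{The congruences}
We return to rigid cohomology over $\F_q$. By the trace formula \cite{ELS}, the number of rational points of a projective scheme is the alternating sum of the traces of Frobenius on its cohomology. A piece with slopes $\ge\mu$ contributes a $p$-adic multiple of $q^\mu$.

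\begin{proof}[Proof of Theorem \ref{thm1.2}]
The homogeneous coordinate ring $R$ of $X$ is Cohen--Macaulay of dimension $n+1\ge 2$. So $X$ is geometrically connected, the canonical module of $R$ is $R(-r)$, and $X$ is $m$-regular with $m=n+2-r$. One has $m=1$ only if $X$ is a linear space, and then $R$ has growth $2$. Otherwise $R$ has growth $m$ by Lemma \ref{lem3.1}(i).

(i) We may assume $\mu\ge 1$. The $s$ forms are a regular sequence in $R$. So $Y$ is $m_Y$-regular with $m_Y=m+\sum(d_j-1)$, and
\[
(n-s)+2-m_Y=r-\sum d_j .
\]
If $m_Y=1$, then $X$ and $Y$ are linear spaces, and the assertion is clear. So let $m_Y\ge 2$. Then $n-s\ge 1$. By Lemma \ref{lem3.1}(ii), the homogeneous coordinate ring of $Y$ has growth $\max(d,d_1,\dots,d_s)$. By Theorem \ref{thm1.1}, the slopes on $H^i(Y)$ are at least $\mu$ for $i\ge n-s$.

The same holds for $H^i(X)$. If $m\ge 2$, this follows from Corollary \ref{cor3.3} for $n-s\le i\le n$, and from Theorem \ref{thm1.1} for $i\ge n$. If $m=1$, it follows from $\mu\le\lceil(n-s)/2\rceil$. In degrees $i<n-s$, the groups $H^i(X)$ and $H^i(Y)$ agree by \eqref{3.3}. The trace formula gives the congruence.

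(ii) We may assume that $\lambda\ge 1$ and that $X$ is not linear. Then $m\ge 2$ and $1\le 2r-n\le n$. The $\ell$-adic and crystalline Betti numbers of $X$ agree \cite{KM}. So by Proposition \ref{prop4.2}, one has $H^i(X)=H^i(\P^n)$ for $i<2r-n$. For $i\ge 2r-n$, Corollary \ref{cor3.3} and Theorem \ref{thm1.1} show that the slopes on $H^i(X)$ are at least
\[
\Big\lceil\frac{2r-n+2-m}{d}\Big\rceil=\lambda .
\]
The same is then true for $H^i(\P^n)$, which embeds in $H^i(X)$. We conclude by the trace formula.
\end{proof}

\begin{rmk}
In characteristic $p$, the intermediate cohomology of line bundles on a smooth Fano variety need not vanish. Waldron and Witaszek \cite{WW} even give an example with $H^1(X,\sO_X)\ne 0$. If one drops the Cohen--Macaulay hypothesis, the proof of (ii) still shows the following. A smooth, geometrically connected, $m$-regular variety $X\subset\P^N$ of dimension $n$, with $m\ge 2$ and $\omega_X\cong\sO_X(-r)$, satisfies $|X(\F_q)|\equiv|\P^n(\F_q)|$ modulo $q^{\lfloor(2r-n+1)/m\rfloor}$.
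\end{rmk}

\subsection{Example}
Let $X=G(a,b)$ be a Grassmannian in its Pl\"ucker embedding. In every characteristic, its homogeneous coordinate ring is Cohen--Macaulay and has a quadratic Gr\"obner basis, so it is Koszul. Thus $d=2$ and $r=b$. By Theorem \ref{thm1.2}(i), every complete intersection $Y\subset X$ of type $(d_1,\dots,d_s)$, however singular, satisfies
\[
|Y(\F_q)|\equiv|G(a,b)(\F_q)| \ \text{ modulo } q^\mu,\qquad \mu=\Big\lceil\frac{b-\sum d_j}{\max(2,d_1,\dots,d_s)}\Big\rceil .
\]
The number of Pl\"ucker relations plays no role.

For $G(2,5)$, part (ii) gives $\lambda=2$. This is optimal, since $|G(2,5)(\F_q)|\equiv 1+q+2q^2$ modulo $q^3$. A quadric section $Y$ of $G(2,5)$ is defined by six quadrics in $\P^9$, so that \eqref{1.1} gives no information on it. Theorem \ref{thm1.2} shows that $|Y(\F_q)|\equiv 1+q$ modulo $q^2$.

\end{document}
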